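\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\BL}{\mathrm{BL}}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title{Holomorphic invariance characterizes planar Brownian motion and the Brownian loop measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

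\begin{abstract}
We prove a converse to L\'evy's conformal invariance theorem. If the law of a random planar curve, taken up to time change, is invariant under rotations, dilations and the single map $z\mapsto z+z^2$, then the curve is a Brownian motion. No Markov, martingale or moment assumption is made. We also prove that, up to a constant, the Brownian loop measure is the only locally finite measure on loops that is invariant under pull-back by holomorphic maps. The uniqueness theorems of conformal restriction theory identify outer boundaries. Our results identify the whole curve, by using maps that are not injective. As a by-product, the weight $1/(e^\ell-1)$ in the length spectrum identity of Wang and Xue is the only one possible.
\end{abstract}

\section{Introduction}

L\'evy~\cite{Lev48} discovered that the image of a planar Brownian motion under a non-constant holomorphic map is a time-changed Brownian motion. Lawler and Werner~\cite{LW00} realized that conformal invariance, together with a restriction property, is strong enough to identify features of an otherwise unknown random set. Their idea led to the classification of chordal and radial restriction measures~\cite{LSW03,Wu15}, and to Werner's theorem~\cite{Wer08} that there is essentially one conformally invariant measure on simple loops.

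These results have since been extended to non-zero central charge $c$. Baverez and Jego~\cite{BJ24} proved the uniqueness of the Malliavin--Kontsevich--Suhov loop measures~\cite{KS07} for $c\le1$. Cai and Gao~\cite{CG25} treated the loop, chordal and radial cases for $c\in(0,1]$ by means of loop soups. Negative central charges in the chordal and radial cases were then settled in~\cite{Cai26,Xie26}.

All of these theorems concern simple curves or filled sets. None of them characterizes Brownian motion or the Brownian loop measure, the objects from which the theory is built. Indeed, their hypotheses cannot do so. Whole-plane $\SLE_6$ has the same invariance under injective conformal maps as Brownian motion~\cite{LSW01,LSW03}, and many measures on loops besides the Brownian one satisfy conformal restriction. The classical characterizations of Brownian motion assume instead some structure in time, such as a martingale property or the strong Markov property; see e.g.~\cite{BGM62,OS82}.

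L\'evy's theorem, however, does not require the map to be injective. In this paper we show that this additional symmetry determines everything, including the interior of the trace and the order in which it is drawn. To our knowledge, no characterization of Brownian motion or of its loop measure by symmetry alone was available before. The results for curves and for loops are stated in Sections~\ref{sec:intro-curve} and~\ref{sec:intro-loop}, and two applications are given in Section~\ref{sec:app}.

\subsection{Planar Brownian motion}\label{sec:intro-curve}

A \emph{path} is a continuous map from a compact interval to $\C$. The distance between two paths is the infimum of their uniform distance over increasing reparametrizations. Paths at distance zero are identified, and the resulting space is Polish. A \emph{random curve} is a continuous process $(X_t)_{t\ge0}$ in $\C$ with $X_0=0$ and $\sup_t|X_t|=\infty$ a.s. We write $\D$ for the unit disk and $X^{[R]}$ for the path $X$ stopped on leaving $R\D$.

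\begin{definition}
Two random curves $X,Y$ have the same law up to time change, written $X\sim Y$, if $X^{[R]}$ and $Y^{[R]}$ have the same law for all $R>0$. A non-constant polynomial $f$ with $f(0)=0$ preserves $X$ if $f(X)\sim X$.
\end{definition}

By L\'evy's theorem, a planar Brownian motion $B$ started at $0$ is preserved by every such polynomial. Our first main result is a converse.

\begin{theorem}\label{thm:curve}
Let $X$ be a random curve preserved by the maps $z\mapsto az$, $a\in\C\setminus\{0\}$, and by $z\mapsto z+z^2$. Then $X\sim B$.
\end{theorem}

The quadratic map cannot be replaced by monomials, all of which preserve a straight ray in a uniform direction. Nor can it be replaced by conformal maps of simply connected domains, because of $\SLE_6$.

The proof has two parts. The first is an explicit description of the topology of $X$.

\begin{theorem}\label{thm:geodesic}
Let $X$ be as in Theorem~\ref{thm:curve}, and let $P\subset\D\setminus\{0\}$ be finite and non-empty. Then $X^{[1]}$ a.s.\ avoids $P$. Its endpoint and its homotopy class in $\overline\D\setminus P$ have the same joint law as those of the hyperbolic geodesic ray of $\D\setminus P$ started from $0$ in a uniform direction.
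\end{theorem}

To prove this, we approximate the universal covering map of $\D\setminus P$ by compositions of quadratic polynomials, using the Koebe--Carath\'eodory square root construction (see~\cite{FHW88}). It follows that the lift of $X$ has the same law as $X$, so that its endpoint is uniform. This is a version for covering spaces of the principle that exit distributions determine hulls~\cite{LSW03}. For Brownian motion itself, lifting to the universal cover is classical~\cite{Dav79,LM84}.

Homotopy classes do not see the parts of a curve that retrace themselves. The second part of the proof shows that there are none. In a suitable cover, a retraced piece would force the lift to come arbitrarily close to the unit circle and then return to a fixed compact set, which is incompatible with the continuity of $X$.

\subsection{The Brownian loop measure}\label{sec:intro-loop}

A \emph{loop} is a non-constant continuous map $\eta:\R/\Z\to\C$, with the analogous distance and identification. Thus loops are oriented and unrooted. A Borel measure $\mu$ on loops is \emph{locally finite} if $\mu[\eta\subset R\D,\ \diam\eta\ge\delta]<\infty$ for all $R,\delta>0$. The basic example is the Brownian loop measure $\mu^\BL$ of Lawler and Werner~\cite{LW04}.

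Let $f$ be a non-constant holomorphic function on a domain $D\subset\C$. A \emph{lift} of a parametrized loop $\eta$ is a continuous map $\zeta:\R/\Z\to D$ with $f\circ\zeta=\eta$.

\begin{definition}\label{def:inv}
A measure $\mu$ on loops is holomorphically invariant if, for all such $D,f$ and all Borel functions $\Phi\ge0$,
\begin{equation}\label{eq:inv}
\int_{\{\zeta\subset D\}}\Phi(\zeta)\,\mu(d\zeta)=\int\sum_{\zeta\text{ lift of }\eta}\Phi(\zeta)\,\mu(d\eta).
\end{equation}
\end{definition}

The sum does not depend on the parametrization of $\eta$.\footnote{We work with completed measures. The sum in~\eqref{eq:inv}, and the events below that assert the existence of certain times or maps, are described by analytic sets and are therefore measurable.} When $f$ is injective, \eqref{eq:inv} is the usual conformal restriction property with $c=0$. That property is shared by $\mu^\BL$, by Werner's measure with either orientation, and by the measure on Brownian loops traversed $k$ times. Our second main result says that only the first survives when the word ``injective'' is deleted.

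\begin{theorem}\label{thm:loop}
A locally finite measure on loops is holomorphically invariant if and only if it equals $\lambda\mu^\BL$ for some $\lambda\in[0,\infty)$.
\end{theorem}

Nothing is assumed about the loops. A priori they might fill open sets or retrace themselves.

Again the first step is an explicit formula. A free homotopy class $\gamma$ in a hyperbolic domain is \emph{essential} if it contains a closed geodesic. We write $\ell_\gamma$ for the length of this geodesic and $m_\gamma$ for the number of times it runs around a primitive one.

\begin{theorem}\label{thm:mass}
Let $\mu$ be locally finite and holomorphically invariant. There is $\lambda\in[0,\infty)$ such that, for every hyperbolic domain $\Omega\subset\C$ and every essential class $\gamma$ in $\Omega$,
\[
\mu[\eta\subset\Omega,\ \eta\in\gamma]=\frac{\lambda}{m_\gamma\,(e^{\ell_\gamma}-1)}.
\]
\end{theorem}

For $\mu=\mu^\BL$ this formula holds with $\lambda=1$ by Wang and Xue~\cite[Lemma 3.2]{WX25}; see also~\cite{Law11,LJ17} for earlier cases. We use their result as an input.

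Excluding retraced pieces is harder for loops than for curves. We use the maps $z\mapsto z^n$ to show that turning points would be as easy to hit as the Brownian trace itself. This is impossible, since a loop has only finitely many macroscopic turning points.

\subsection{Applications}\label{sec:app}

Theorem~\ref{thm:curve} implies that two polynomials suffice to characterize Brownian motion.

\begin{corollary}\label{cor:two}
Let $\omega=e^{\sqrt2+i}$. If a random curve $X$ is preserved by $z\mapsto ez$ and by $z\mapsto\omega z+z^2$, then $X\sim B$.
\end{corollary}

\begin{proof}
Suppose that polynomials $f_k$ preserve $X$ and converge locally uniformly to $z\mapsto az$, with $a\ne0$. Fix $R$ and let $R'=2R/|a|$. For large $k$, the path $f_k(X)^{[R]}$ is an initial piece of $f_k(X^{[R']})$. Pass to a subsequential limit of the joint law of $f_k(X)^{[R]}$ and $X^{[R']}$. In the limit, a copy of $X^{[R]}$ is an initial piece of a copy of $aX^{[R']}$. Hence $aX\sim X$.

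In particular $G=\{a\neq0:aX\sim X\}$ is a closed subgroup of $\C\setminus\{0\}$. Let $f(z)=\omega z+z^2$. Since $e\in G$ and $e^kf(e^{-k}z)\to\omega z$, we have $\omega\in G$. The numbers $1,\sqrt2,1/(2\pi)$ are rationally independent, so $G=\C\setminus\{0\}$ by Kronecker's theorem. Finally $\omega^{-2}f(\omega z)=z+z^2$, and Theorem~\ref{thm:curve} applies.
\end{proof}

The second application is deterministic. Let $\A_\ell=\{e^{-2\pi^2/\ell}<|z|<1\}$, the annulus whose core geodesic has length $\ell$. Consider the identity
\begin{equation}\label{eq:puncture}
F(\ell)=\sum_\gamma F(\ell_\gamma),\qquad \ell>0,\ a\in\A_\ell,
\end{equation}
where $\gamma$ ranges over the free homotopy classes in $\A_\ell\setminus\{a\}$ that wind once around $0$. It holds for $F_0(\ell)=1/(e^\ell-1)$, as the simplest case of the length spectrum identity~\cite[Theorem 1.3]{WX25}. The following converse is the analytic core of Theorem~\ref{thm:mass}.

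\begin{theorem}\label{thm:weight}
Let $F:(0,\infty)\to[0,\infty)$ be continuous and non-increasing, with limit $0$ at infinity. If $F$ satisfies~\eqref{eq:puncture}, then $F=\lambda F_0$ for some $\lambda\ge0$.
\end{theorem}

\medskip
\textbf{Organization of the paper.}
Theorems~\ref{thm:curve} and~\ref{thm:geodesic} are proved in Section~\ref{sec:curve}, and Theorems~\ref{thm:mass} and~\ref{thm:weight} in Section~\ref{sec:mass}. Section~\ref{sec:retrace} completes the proof of Theorem~\ref{thm:loop}, and Section~\ref{sec:further} collects open questions. The appendices contain a topological lemma and an estimate on the Wiener sausage.

\section{Invariant random curves}\label{sec:curve}

We first explain how to recover a curve from its homotopy classes. We regard loops as $1$-periodic functions on $\R$. We write $\eta[s,t]$ for a sub-path, and we use the same letter for a curve and its trace.

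A closed path is \emph{null} if it is contractible in $\C\setminus P$ for every finite set $P$ that it avoids. A homotopy relation between given curves is unaffected by small displacements of the punctures, as one sees by applying a homeomorphism supported near $P$. It is therefore enough to test punctures taken from any dense set.

Every non-constant path or loop has a parametrization that is not constant on any interval. We call the curve \emph{reduced} if, in such a parametrization, there is $\eps_0>0$ such that no sub-path of duration in $(0,\eps_0]$ is null. This is a variant of the reduced paths of~\cite{CC06,HL10}. See~\cite{LQ13} for a related reconstruction of Brownian paths from their signature.

Let $P_n=z_0+2^{-n}\Z[i]$ and $Q=\bigcup_{n\ge0}P_n$, where $z_0$ is chosen so that $Q$ avoids $0$ and $\partial\D$. The universal cover of $\C\setminus P_n$ is tiled by lifts of the closed grid squares with their corners removed. The adjacency graph of these \emph{tiles} is a tree.

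For a path $\eta$ avoiding $Q$, take a shortest chain of tiles joining the two endpoints of a lift, breaking ties by a fixed rule. Let $\Pi_n(\eta)$ be the polygon through the centers of the corresponding squares. For a loop that is not contractible in $\C\setminus P_n$, use instead one period of the axis along which its deck transformation translates the tree. In both cases, $\Pi_n(\eta)$ depends only on the homotopy class of $\eta$ in $\C\setminus P_n$, with fixed endpoints for paths and free for loops.

\begin{lemma}\label{lem:top}
Let $\eta$ be a path or a loop avoiding $Q$.
\begin{enumerate}
\item[(i)] Every vertex of $\Pi_n(\eta)$ is within distance $2^{-n}$ of $\eta$.
\item[(ii)] If $\eta$ is reduced, then no non-constant sub-path of $\eta$, of any duration, is null. Moreover, $\Pi_n(\eta)$ is defined for large $n$ and converges to $\eta$.
\end{enumerate}
\end{lemma}

The proof is given in Appendix~\ref{app:top}. For the rest of this section, $X$ is as in Theorem~\ref{thm:curve} and $\tau$ is its exit time from $\D$.

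\subsection{Lifting to the universal cover}

Let $\mathcal S$ be the semigroup generated under composition by the maps $az+bz^2$ with $a\ne0$. For $b\neq0$, such a map is obtained from $z+z^2$ by composing with linear maps on both sides. The polynomials preserving $X$ form a semigroup, because $f(Y)^{[R]}$ is a measurable function of $Y^{[R']}$ when $R'$ is large. Hence every element of $\mathcal S$ preserves $X$.

\begin{lemma}\label{lem:koebe}
Let $\Omega\subsetneq\D$ be a domain containing $0$, and let $p:\D\to\Omega$ be a universal covering map with $p(0)=0$. Then $p$ is a locally uniform limit of elements of $\mathcal S$.
\end{lemma}

\begin{proof}
Call a holomorphic map on a domain \emph{approximable} if it is such a limit. Compositions and locally uniform limits of approximable maps are approximable.

The $k$-th iterate of $z+tz^2/k$ is the Euler scheme for $\dot z=tz^2$. It converges to $z/(1-tz)$ locally uniformly on $\{z:tz\notin[1,\infty)\}$. Hence a M\"obius map fixing $0$ is approximable on any disk that contains $0$ and not its pole.

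For $v\in\D\setminus\{0\}$, let $M_v(z)=(v-z)/(1-\bar vz)$, choose $w$ with $w^2=v$, and set $b_v(z)=M_v(M_w(z)^2)$. This is a proper self-map of $\D$ of degree two. Its only critical value is $v$, and
\[
b_v(0)=0,\qquad |b_v'(0)|=\frac{2\sqrt{|v|}}{1+|v|}.
\]
It is approximable, being the composition of $M_w-w$, of $u\mapsto2wu+u^2$, and of $u\mapsto M_v(u+v)$ on the disk $\D-v$.

Set $\Omega_0=\Omega$. Given $\Omega_n$, let $v_n$ be a point of $\D\setminus\Omega_n$ of least modulus, and let $\Omega_{n+1}\subsetneq\D$ be the component of $b_{v_n}^{-1}(\Omega_n)$ containing $0$. The map $h_n=b_{v_0}\circ\dots\circ b_{v_{n-1}}$ is approximable on $\D$ and restricts to a covering $\Omega_n\to\Omega$. Schwarz's lemma, applied to its inverse branch on $|v_0|\D$, gives $|h_n'(0)|\ge|v_0|$. The factors $|b_{v_n}'(0)|$ must therefore tend to $1$, so $|v_n|\to1$.

Write $p=h_n\circ g_n$, where $g_n:\D\to\Omega_n$ is a universal covering fixing $0$. The same use of Schwarz's lemma gives $|g_n'(0)|\ge|v_n|$. Along a subsequence, $h_n$ converges and $g_n$ converges to a rotation $g$. Then $p=\lim h_n\circ g$.
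\end{proof}

\begin{proposition}\label{prop:lift}
Let $P\subset\D\setminus\{0\}$ be finite and non-empty, and let $p:\D\to\D\setminus P$ be a universal covering with $p(0)=0$. Almost surely, $X^{[1]}$ avoids $P$, and the lift $\wt X$ of $X|_{[0,\tau)}$ started at $0$ extends continuously to time $\tau$. The path $\wt X$ has the same law as $X^{[1]}$.
\end{proposition}

\begin{proof}
Let $\sigma\le\tau$ be the exit time of $X$ from $\D\setminus P$, and define $\wt X$ on $[0,\sigma)$. Take $f_k\in\mathcal S$ converging to $p$, and fix $r<1$. For large $k$, the path $f_k(X^{[r]})$ lies in $\D$, so it is an initial piece of $f_k(X)^{[1]}$.

The pairs $(X^{[r]},f_k(X)^{[1]})$ have marginals that do not depend on $k$. Let $(Z,Y)$ be a subsequential limit in law. Being an initial piece is a closed relation, so $p(Z)$ is an initial piece of $Y$. Since $Z$ reaches modulus $r$ only at its end, $Z$ is the lift of $Y$ stopped on leaving $r\D$. As $Y$ has the law of $X^{[1]}$, we conclude that $\wt X^{[r]}$ has the law of $X^{[r]}$.

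Let $\sigma_r$ be the exit time of $\wt X$ from $r\D$, so that $\sigma_r\uparrow\sigma$. By the equality in law just proved and the continuity of $X$, we have $\sup_{r<r'<1}\diam\wt X[\sigma_r,\sigma_{r'}]\to0$ a.s.\ as $r\uparrow1$. Hence $\wt X$ extends continuously to time $\sigma$, and the extension has the law of $X^{[1]}$.

By rotation invariance, $\wt X_\sigma$ is uniform on $\partial\D$. If $X_\sigma\in P$, then $\wt X_\sigma$ is one of the countably many parabolic fixed points of the deck group. This has probability zero, so $\sigma=\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geodesic}]
By Schwarz reflection, $p$ extends to a covering $\D\cup O\to\overline\D\setminus P$, where $O$ is an open subset of $\partial\D$. The path $\wt X$ ends at a uniform point of $\partial\D$, which lies in $O$. It is homotopic in $\D\cup O$ to the radius ending at that point. Now apply $p$.
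\end{proof}

\subsection{The proof of Theorem~\ref{thm:curve}}

We will use the following consequence of the Schwarz--Pick lemma. Let $\Delta\subset\D\setminus\{0\}$ be a closed disk, and let $\Omega^\Delta_m=\D\setminus(P_m\cap\Delta)$. For $w\notin Q$ in the interior of $\Delta$, the hyperbolic distance satisfies
\begin{equation}\label{eq:far}
d_{\Omega_m^\Delta}(0,w)\to\infty\qquad\text{as }m\to\infty.
\end{equation}
Indeed, it is at least $d_{\D\setminus\{a_m\}}(0,w)$, where we may choose $a_m\in P_m\cap\Delta$ tending to $w$.

\begin{proposition}\label{prop:reduced}
Almost surely, no non-constant sub-path of $X$ is null.
\end{proposition}

\begin{proof}
By scaling, it suffices to consider times before $\tau$. By Proposition~\ref{prop:lift}, $X^{[1]}$ a.s.\ avoids $Q$. Let $E$ be the event that there are times $s<r<t<\tau$ such that $X[s,t]$ is null and $X_r\notin X[0,s]$.

\emph{Step 1: $E$ has probability zero.} On $E$, there is a closed disk $\Delta\subset\D$ with rational center and radius that avoids $X[0,s]$ and contains $X_r$ in its interior. Fix $\Delta$, and let $Y^m$ be the lift of $X$ to the universal cover of $\Omega_m^\Delta$.

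Since $X[s,t]$ is null, $Y^m_t=Y^m_s$. Choose a smooth path homotopic to $X[0,s]$ in $\D\setminus\Delta$. Its hyperbolic length in $\D\setminus\Delta$ bounds $d_\D(0,Y^m_s)$ for all $m$. On the other hand, $|Y^m_r|\to1$ by~\eqref{eq:far}. Thus there is a rational $\rho<1$ with the following property: for every $\rho'<1$ and all large $m$, the path $Y^m$ visits $\rho\overline\D$ after reaching modulus $\rho'$.

Each $Y^m$ has the law of $X^{[1]}$. By Fatou's lemma, for fixed $\Delta$ and $\rho$, the probability of this property is at most
\[
\inf_{\rho'<1}\mathbb P\big[X^{[1]}\text{ visits }\rho\overline\D\text{ after reaching modulus }\rho'\big].
\]
This is zero, because $\max|X|<1$ up to the last visit of $X^{[1]}$ to $\rho\overline\D$.

\emph{Step 2: reduction to $E$.} Let $X^n$ be the lift of $X$ under a universal covering $p_n:\D\to\D\setminus P_n$ fixing $0$, and let $\wh X_u=(X^n_u)_{n}$. For $u<u'<\tau$, we have $\wh X_u=\wh X_{u'}$ if and only if $X[u,u']$ is null.

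Suppose that some non-constant sub-path is null. Then $\wh X$ visits two distinct points in the order $x,y,x$. Starting from the first visit to whichever of $x,y$ is reached first, we obtain times $s<r<t<\tau$ with
\[
\wh X_s=\wh X_t,\qquad \wh X_r\notin\wh X[0,s].
\]
Since $p_{n+1}$ factors through $p_n$, the compact sets $\{u\le s:X^n_u=X^n_r\}$ decrease in $n$. Their intersection is empty, so $X^n_r\notin X^n[0,s]$ for some $n$.

For any finite $P'\subset p_n^{-1}(Q)$, a contraction of $X[s,t]$ in $\D\setminus(P_n\cup p_n(P'))$ lifts to a contraction of $X^n[s,t]$ in $\D\setminus P'$. As $p_n^{-1}(Q)$ is dense in $\D$, the path $X^n[s,t]$ is null. Thus $E$ occurs for $X^n$. But $X^n$ has the law of $X^{[1]}$, so this has probability zero by Step 1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
By Theorem~\ref{thm:geodesic}, the law of $\Pi_n(X^{[1]})$ is the same for all random curves satisfying the hypotheses. By Proposition~\ref{prop:reduced} and Lemma~\ref{lem:top}, $\Pi_n(X^{[1]})\to X^{[1]}$ a.s. Since $B$ satisfies the hypotheses, $X^{[1]}$ and $B^{[1]}$ have the same law. Scaling gives $X\sim B$.
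\end{proof}

Proposition~\ref{prop:reduced} applies in particular to $B$. Any half of a Brownian loop, recentered at its starting point, is absolutely continuous with respect to Brownian motion. Hence $\mu^\BL$-a.e.\ loop is reduced.

\section{Masses of homotopy classes}\label{sec:mass}

We begin with the easy direction of Theorem~\ref{thm:loop}.

\begin{lemma}
The measure $\mu^\BL$ is holomorphically invariant.
\end{lemma}

\begin{proof}
Countable sets are polar, so we may remove the critical points of $f$ from $D$. Equip $D$ with the metric $|f'|^2|dz|^2$, for which $f$ is a local isometry. Brownian motion on $D$ started at $z$ is the lift of planar Brownian motion started at $f(z)$, for as long as that lift exists. So the unnormalized bridge measure of duration $t$ at $z$ is obtained from the planar one at $f(z)$ by lifting from $z$ and keeping the closed lifts.

Integrate against $dt/t$ and the area of this metric, and change variables to $f(z)$. We find that the right side of~\eqref{eq:inv} is the integral of $\Phi$ under the Brownian loop measure of the metric $|f'|^2|dz|^2$ on $D$. This measure depends only on the conformal class of the metric~\cite[Theorem 2.2]{WX25}, so it is the restriction of $\mu^\BL$ to loops in $D$.
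\end{proof}

From now on, $\mu$ is locally finite and holomorphically invariant. In particular, it is invariant under the maps $z\mapsto az+b$. We write $\|\eta\|=\max|\eta|$.

\subsection{A priori properties of $\mu$}

\begin{lemma}\label{lem:polar}
Any given point is avoided by $\mu$-a.e.\ loop.
\end{lemma}

\begin{proof}
It suffices to consider the origin. By dilation invariance and local finiteness, there is $\kappa<\infty$ such that $\mu[0\in\eta,\ e^{-x}<\|\eta\|\le1]=\kappa x$ for all $x>0$. A loop through $0$ has at least $n$ lifts under $z\mapsto z^n$: choose a continuous $n$-th root on each excursion from $0$, and multiply by the roots of unity. Hence~\eqref{eq:inv} gives $\kappa/n\ge n\kappa$. So $\kappa=0$, and we conclude by dilation invariance.
\end{proof}

Consequently, a.e.\ loop avoids $Q$ and has a nowhere dense trace.

\begin{lemma}\label{lem:essential}
For $\mu$-a.e.\ $\eta$ there is $n$ such that $\eta$ lies in $n\D\setminus P_n$ and its class there is essential.
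\end{lemma}

\begin{proof}
A non-essential class in $n\D\setminus P_n$ is either trivial or a non-zero power of a small circle around one puncture. If $\eta$ winds around one point, then for large $n$ it winds around at least two punctures. So a loop avoiding $Q$ for which the conclusion fails is null.

Suppose that null loops have positive mass. After an affine change of coordinates, there are $r>0$, a closed disk $\Delta\subset\D\setminus r\D$, and a set $E$ of positive mass, consisting of null loops in $\D\setminus Q$ that meet both $\frac r2\D$ and the interior of $\Delta$.

Let $p_m:\D\to\Omega_m^\Delta$ be a universal covering fixing $0$. By Schwarz's lemma, its inverse branch on $r\D$ maps $\frac r2\D$ into $\frac12\D$. Thus each loop of $E$ has a lift $\zeta_m$ under $p_m$ that meets $\frac12\D$. By~\eqref{eq:far}, $\|\zeta_m\|\to1$. Now~\eqref{eq:inv} and Fatou's lemma give, for every $\rho<1$,
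\[
\mu[E]\le\mu\big[\zeta\subset\D,\ \zeta\cap\tfrac12\D\ne\emptyset,\ \|\zeta\|\ge\rho\big].
\]
For $\rho>\frac12$ these events have finite mass, and they decrease to the empty set as $\rho\uparrow1$. This is a contradiction.
\end{proof}

Let $\mu_\ell$ be the restriction of $\mu$ to the loops in $\A_\ell$ that wind once around $0$, and let $F(\ell)$ be its total mass. Define $\mu_\ell^\BL$ in the same way.

Let $\gamma$ be an essential class in a domain $\Omega$, represented by an element $g$ of the fundamental group. The cover of $\Omega$ associated with $\langle g\rangle$ is an annulus. It gives a holomorphic covering $p_\gamma:\A_{\ell_\gamma}\to\Omega$ that sends loops winding once around $0$ into $\gamma$. The subgroup $\langle g\rangle$ has index $m_\gamma$ in the centralizer of $g$. So a loop in $\gamma$ has exactly $m_\gamma$ lifts that wind once, and other loops have none. By~\eqref{eq:inv},
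\begin{equation}\label{eq:cover}
(p_\gamma)_*\mu_{\ell_\gamma}=m_\gamma\,\mu|_\gamma,\qquad\text{and in particular}\qquad\mu[\gamma]=F(\ell_\gamma)/m_\gamma.
\end{equation}

\subsection{The proof of Theorems~\ref{thm:mass} and~\ref{thm:weight}}

\begin{proof}[Proof of Theorem~\ref{thm:mass}, assuming Theorem~\ref{thm:weight}]
The function $F$ is finite by local finiteness. It is non-increasing and tends to $0$, since the annuli $\A_\ell$ decrease to the empty set. A jump of $F$ would give positive mass to the loops in $\D$ that wind once and have a prescribed value of $\min|\eta|$. Dilating would give uncountably many disjoint sets of that mass inside a set of finite mass. So $F$ is continuous.

Every class in $\A_\ell\setminus\{a\}$ that winds once around $0$ is essential and primitive. Hence Lemma~\ref{lem:polar} and~\eqref{eq:cover} give~\eqref{eq:puncture}. We conclude by Theorem~\ref{thm:weight} and~\eqref{eq:cover}.
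\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
Fix $\ell$, and let $a\uparrow1$ along the real axis. The fundamental group of $\A_\ell\setminus\{a\}$ is freely generated by a loop $g$ around the inner boundary and a loop $u$ around $a$. Let $\ell_a$ be the geodesic length of $g$. Since $\A_\ell\cap a\D\subset\A_\ell\setminus\{a\}\subsetneq\A_\ell$, we have $\ell_a>\ell$ and $\ell_a\to\ell$.

As a deck transformation, $g$ is hyperbolic and $u$ is parabolic, with a different fixed point. After conjugating in $\mathrm{GL}_2(\R)$, and replacing $u$ by $u^{-1}$ if necessary, we can write
\[
g^j=\begin{pmatrix}C_j&S_j\\S_j&C_j\end{pmatrix},\qquad u=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad t>0,
\]
with $C_j=\cosh(j\ell_a/2)$ and $S_j=\sinh(j\ell_a/2)$. Put $T=tS_1$, so that $\operatorname{tr}(gu^k)=2C_1+kT$.

One of $gu^{\pm1}$ is the class of the outer boundary. Any loop in this class winds around both $a$ and $0$, and so it passes through a point of modulus greater than $a$. Its length, even in the metric of $\A_\ell$, therefore tends to infinity as $a\uparrow1$. Hence $T\to\infty$ and $t\to\infty$. Geodesic lengths depend continuously on $a$, since a small displacement of $a$ is realized by a nearly conformal quasiconformal map. Thus $T$ takes all large values, and $\ell_a$ takes all values slightly greater than $\ell$.

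Define the non-increasing function $H$ by $H(2\cosh(x/2))=F(x)$ for $x>0$. Then~\eqref{eq:puncture} reads
\begin{equation}\label{eq:words}
F(\ell)-F(\ell_a)=\sum_{k\ne0}H(|2C_1+kT|)+\mathcal R.
\end{equation}
Here $\mathcal R$ is the sum of $F(\ell_w)$ over the cyclic words $w=g^{j_1}u^{k_1}\cdots g^{j_r}u^{k_r}$ with $r\ge2$, all exponents non-zero, and $\sum j_i=1$.

\emph{Step 1: the remainder.} Let $K=\coth(\ell/2)>1$, so that $|C_j/S_j|\le K$, and suppose that $t\ge6K$. The matrix $g^ju^k$ sends the column vector $(z,1)$ to $(C_jy+S_j,\ S_jy+C_j)$, where $y=z+kt$. If $|z|\le2K$, then $|y|\ge4K$ and
\[
|S_jy+C_j|\ge|S_j|(|k|t-3K)\ge\frac{|jk|T}2,\qquad
\Big|\frac{C_jy+S_j}{S_jy+C_j}\Big|\le\frac{K|y|+1}{|y|-K}\le2K.
\]
So $g^ju^k$ preserves the cone $\{|v_1|\le2K|v_2|\}$ and multiplies $|v_2|$ there by at least $|jk|T/2$. The spectral radius $e^{\ell_w/2}$ of $w$ is therefore at least $\prod_i(|j_ik_i|T/2)$. Since $\sum_{j\ne0}j^{-2}=\pi^2/3$,
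\[
\sum_we^{-\ell_w}\le\sum_{r\ge2}\Big(\frac{4\pi^4}{9T^2}\Big)^r=O(T^{-4}).
\]
Thus $\mathcal R=O(T^{-4})$ whenever $F(x)=O(e^{-x})$ as $x\to\infty$. This applies to $F_0$, for which $H(y)\sim y^{-2}$. Hence~\eqref{eq:words} gives
\begin{equation}\label{eq:F0}
F_0(\ell)-F_0(\ell_a)=(1+o(1))\frac{\pi^2}{3T^2}.
\end{equation}

\emph{Step 2: comparison with $F_0$.} Being monotone, $F$ is differentiable at some point $\ell_*$. Put $\lambda=F'(\ell_*)/F_0'(\ell_*)\ge0$. At $\ell=\ell_*$, \eqref{eq:words} and~\eqref{eq:F0} give $H(2C_1+T)=O(T^{-2})$. Therefore $F(x)=O(e^{-x})$, and $\mathcal R=O(T^{-4})$ for every $\ell$.

Let $\Sigma(T)=2\sum_{k\ge1}H(kT)$, and let $M$ be an upper bound for $2C_1$ as $a\uparrow1$. The sum in~\eqref{eq:words} lies between $\Sigma(T+M)$ and $\Sigma(T-M)$. Taking $\ell=\ell_*$, we deduce that $T^2\Sigma(T)\to\lambda\pi^2/3$ as $T\to\infty$. The function $\Sigma$ does not depend on $\ell$. So for \emph{every} $\ell$,
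\[
\frac{F(\ell)-F(\ell_a)}{F_0(\ell)-F_0(\ell_a)}\to\lambda.
\]
The continuous function $F-\lambda F_0$ thus has right derivative zero everywhere. It is constant, and it vanishes at infinity.
\end{proof}

\section{Retracing}\label{sec:retrace}

This section completes the proof of Theorem~\ref{thm:loop}. If $\lambda=0$ in Theorem~\ref{thm:mass}, then $\mu=0$ by Lemma~\ref{lem:essential}. We may therefore assume that $\lambda=1$. We first show that a $\mu$-typical loop moves back and forth along a Brownian loop, and then that it never moves back.

A \emph{factorization} of a loop $\eta$ with nowhere dense trace is a representation $\eta=\beta\circ\theta$. Here $\beta$ is a reduced loop, parametrized so as not to be constant on any interval, and $\theta:\R\to\R$ is continuous with $\theta(t+1)=\theta(t)+1$. Then $\eta$ and $\beta$ have the same trace, and they are homotopic within it.

The trace avoids some translate of $Q$, by Baire's theorem, so Lemma~\ref{lem:top}(ii) applies to $\beta$. It shows that $\theta(s)=\theta(t)$ if and only if $\eta[s,t]$ is null. Hence a factorization is unique up to an increasing reparametrization of $\beta$.

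A \emph{retreat} of $\eta$ is a connected component $(s,t)$ of the open set $\{u:\theta(u)<\max_{u'\le u}\theta(u')\}$. Its \emph{tip} is the point $\eta(s)$. If there is no retreat, then $\theta$ is non-decreasing and $\eta=\beta$ as loops.

Being reduced is a local property, and it is preserved by conformal maps of disks. So if $f$ is holomorphic and locally injective near $\eta$, then $f\circ\eta=(f\circ\beta)\circ\theta$ is a factorization. In particular, $f$ preserves retreats and maps tips to tips.

\begin{proposition}\label{prop:factor}
Almost every loop under $\mu$ has a factorization, and the image of $\mu$ under $\eta\mapsto\beta$ is $\mu^\BL$.
\end{proposition}

\begin{proof}
We first prove the corresponding statement for $\mu_\ell$ and $\mu_\ell^\BL$.

\emph{Step 1: construction of $\beta$.} Let $\gamma_n$ be the class of $\eta$ in $\A_\ell\setminus P_n$. It is essential and primitive, and it determines the earlier classes. By Theorem~\ref{thm:mass}, the sequence $(\gamma_n)$ has the same distribution under $\mu_\ell$ as under $\mu_\ell^\BL$. Under the latter, $\Pi_n(\eta)\to\eta$ by Lemma~\ref{lem:top}. Hence under $\mu_\ell$ the polygons $\Pi_n(\eta)$ converge a.e.\ to a loop $\beta$. This loop has distribution $\mu_\ell^\BL$ and belongs to $\gamma_n$ for every $n$.

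\emph{Step 2: the lifts have the same trace.} Let $\eta^n$ and $\beta^n$ be the unique lifts of $\eta$ and $\beta$ under $p_{\gamma_n}$ that wind once around $0$. Fix $n$, restrict to the event $\gamma_n=\gamma$, and write $\A'=\A_{\ell_\gamma}$. By~\eqref{eq:cover}, $\eta^n$ and $\beta^n$ have distributions $\mu_{\ell_\gamma}$ and $\mu^\BL_{\ell_\gamma}$.

For any finite $P'\subset p_\gamma^{-1}(Q)$, a homotopy from $\eta$ to $\beta$ in $\A_\ell\setminus(P_n\cup p_\gamma(P'))$ lifts to a homotopy from $\eta^n$ to $\beta^n$ in $\A'\setminus P'$. Displacing the punctures slightly, we see that $\eta^n$ and $\beta^n$ are homotopic in $\A'\setminus P_m$ for all $m$. So $\Pi_m(\eta^n)=\Pi_m(\beta^n)$, and Lemma~\ref{lem:top} shows that the trace of $\beta^n$ is contained in that of $\eta^n$.

Let $\Delta\subset\A'$ be a closed disk. The event that $\eta^n$ avoids $\Delta$ is contained in the event that $\beta^n$ does. Summing Theorem~\ref{thm:mass} over the classes in $\A'\setminus\Delta$ that wind once around $0$, we see that these events have the same finite mass. Using countably many disks, we conclude that $\eta^n$ and $\beta^n$ a.e.\ have the same trace.

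\emph{Step 3: construction of $\theta$.} Fix parametrizations, with that of $\beta$ nowhere constant, and let $\wh\eta=(\eta^n)_n$ and $\wh\beta=(\beta^n)_n$. We claim that $\wh\beta$ is injective on $\R/\Z$. Suppose that $\wh\beta(y)=\wh\beta(y')$. Choose representatives in $\R$ such that the path of $\beta$ from $y$ to $y'$ has winding number zero around $0$. Its lifts are closed and have winding number zero, so they are contractible in their annuli. The path is thus null, and $y=y'$ by Lemma~\ref{lem:top}(ii).

The covering $p_{\gamma_{n+1}}$ factors through $p_{\gamma_n}$ by a map that preserves winding numbers. By uniqueness of the lifts, this map sends $\eta^{n+1}$ to $\eta^n$ and $\beta^{n+1}$ to $\beta^n$. Hence, for each $t$, the compact sets $\{y\in\R/\Z:\beta^n(y)=\eta^n(t)\}$ decrease in $n$. They are non-empty by Step 2. It follows that $\theta=\wh\beta^{-1}\circ\wh\eta$ is a well-defined continuous self-map of $\R/\Z$, with
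\begin{equation}\label{eq:theta}
\eta=\beta\circ\theta,\qquad\eta^n=\beta^n\circ\theta\quad\text{for all }n.
\end{equation}
It has degree one, since both loops wind once. Lifting $\theta$ to $\R$ gives a factorization.

\emph{Step 4: general loops.} Let $\gamma$ be an essential class in some $n\D\setminus P_n$. By~\eqref{eq:cover}, a.e.\ loop in $\gamma$ has a factorization, and the image of $\mu|_\gamma$ under $\eta\mapsto\beta$ is $\mu^\BL|_\gamma$. Moreover $\eta\in\gamma$ if and only if $\beta\in\gamma$. By Lemma~\ref{lem:essential}, these countably many classes cover a.e.\ loop, under $\mu$ as well as under $\mu^\BL$.
\end{proof}

Next we change coordinates so that a given retreat reaches the outermost point of the loop.

\begin{lemma}\label{lem:outer}
Suppose that the loops with a retreat have positive $\mu$-mass. Then there are an integer $k\ne0$ and $\delta>0$ such that the following set $\mathcal B$ has positive mass. It consists of the loops $\zeta$ that avoid $0$, wind $k$ times around $0$, and have a retreat $(s,t)$ with
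\[
\max_{[s,t]}|\zeta|=\|\zeta\|,\qquad|\zeta(s)|\le e^{-\delta}\|\zeta\|.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:essential} and~\eqref{eq:cover}, the loops with a retreat have positive $\mu_\ell$-mass for some $\ell$. We keep the notation of the previous proof. Let $(s,t)$ be a retreat of $\eta$. Choose an open interval $I\subset\theta([s,t])$ disjoint from $\theta(s)+\Z$, and a point $y\in I$. By the injectivity of $\wh\beta$ and compactness, there is $n$ such that
\[
\beta^n(y)\notin K:=\beta^n(\R\setminus(I+\Z)).
\]

Take $a\in Q$ close to $\beta^n(y)$, and let $w$ be the winding number of $\eta^n$ around $a$. The images of $\eta^n$ under the M\"obius maps $1/(z-a)$ and $z/(z-a)$ avoid $0$, and they wind $-w$ and $1-w$ times around it. Let $M$ be one of these two maps for which the winding number is non-zero, and put $\zeta=M\circ\eta^n$.

If $a$ is close enough to $\beta^n(y)$, then $|M(\beta^n(y))|>\max_K|M|$. By~\eqref{eq:theta}, $\beta^n(I)\subset\eta^n[s,t]$ and $\eta^n(s)\in K$. So $|\zeta|$ attains its maximum on $[s,t]$, and not at $s$.

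There are only countably many choices of $n,\gamma_n,a,M$, of the winding number $k$, and of a rational $\delta$. For each choice, $\eta\mapsto\zeta$ preserves $\mu$ by~\eqref{eq:inv} and~\eqref{eq:cover}. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loop}]
By Proposition~\ref{prop:factor}, it remains to show that a.e.\ loop has no retreat. Suppose otherwise, and let $\mathcal B$ be as in Lemma~\ref{lem:outer}. This set is invariant under dilations, and its loops have diameter at least $(1-e^{-\delta})\|\zeta\|$. So there is $\kappa\in(0,\infty)$ such that
\[
\mu[\zeta\in\mathcal B,\ e^{-1/n}<\|\zeta\|\le1]=\kappa/n\qquad\text{for all }n.
\]

Let $\mathcal T(\eta)$ be the set of tips of those retreats $(s,t)$ for which $\diam\eta[s,t]\ge\frac14$. Retreats are disjoint, so $\mathcal T(\eta)$ is finite by uniform continuity.

Let $\zeta$ belong to the event above, and let $\eta$ be its image under $z\mapsto z^n$. Then $\eta\subset\overline\D$, and $\eta$ winds $kn$ times around $0$. It has a retreat whose tip has modulus at most $e^{-\delta n}$ and which reaches modulus at least $e^{-1}$. For large $n$, this tip belongs to $\mathcal T(\eta)$. A loop avoiding $0$ has at most $n$ lifts under $z\mapsto z^n$, so~\eqref{eq:inv} gives
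\[
\mu\big[\eta\subset\overline\D,\ \eta\text{ winds }kn\text{ times around }0,\ \dist(0,\mathcal T(\eta))\le e^{-\delta n}\big]\ge\kappa/n^2.
\]
These events are disjoint for different $n$. Summing over $N<n\le2N$ and putting $\eps=e^{-\delta N}$, we get for large $N$
\[
\mu\big[\eta\subset\overline\D,\ \dist(0,\mathcal T(\eta))\le\eps\big]\ge\frac\kappa{4N}.
\]

Let $G=\{\eta\subset2\overline\D,\ \diam\eta\ge\frac14\}$, which has finite mass. Write $S^{(\eps)}$ for the closed $\eps$-neighborhood of a set $S$. Translate the last bound by $z\in\D$ and integrate over $z$. This gives
\begin{equation}\label{eq:contra}
\int_GN\Area\big(\mathcal T(\eta)^{(\eps)}\big)\,\mu(d\eta)\ge\frac{\pi\kappa}4.
\end{equation}

As $N\to\infty$, the integrand tends to zero pointwise, because $\mathcal T(\eta)$ is finite. It is also at most $N\Area(\beta^{(\eps)})$. By Proposition~\ref{prop:factor} and Lemma~\ref{lem:sausage}, this is bounded in $L^2(\mu|_G)$. The integrands are thus uniformly integrable, and the left side of~\eqref{eq:contra} tends to zero. This contradiction completes the proof.
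\end{proof}

\section{Discussions and open questions}\label{sec:further}

We close with three questions that the arguments above do not settle.

\medskip
\noindent\textbf{Other polynomials.} The map $z+z^2$ enters only through Lemma~\ref{lem:koebe}. Does Theorem~\ref{thm:curve} remain true when it is replaced by an arbitrary polynomial fixing $0$ that is not a monomial? When $f''(0)=0$, our approximation of M\"obius maps is no longer available.

\medskip
\noindent\textbf{Locally injective maps.} Critical points of $f$ are used only in Lemma~\ref{lem:polar}. So Theorem~\ref{thm:loop} still holds if~\eqref{eq:inv} is required only for locally injective $f$, provided that a.e.\ loop avoids any given point. We do not know whether this weaker invariance admits a measure on loops of positive area.

\medskip
\noindent\textbf{Injective maps and central charge.} Under injective maps alone, the outer boundary is determined but the interior is not. It would be interesting to describe all possible interiors. One may also ask whether the loop-catchers of~\cite{Cai26} and the loop soup clusters used in~\cite{CG25} are singled out, among sets with the same outer boundary, by a symmetry analogous to~\eqref{eq:inv}.

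\appendix

\section{Proof of Lemma~\ref{lem:top}}\label{app:top}

Lift $\eta$ to the universal cover of $\C\setminus P_n$. Call $s\le t$ an \emph{$n$-chord}, of length $t-s$, if the lift lies in a common tile at times $s$ and $t$.

Each side shared by two tiles separates the cover. So the lift hits, in order, the sides between consecutive tiles of the chain defining $\Pi_n(\eta)$. Let $t_i$ be the first hitting times of these sides. For a loop, these times are finite and periodic, since the lift travels from one end of the axis to the other. Consecutive times $t_i,t_{i+1}$ form a chord. For a path, so do the initial time with the first $t_i$, and the last $t_i$ with the final time. In particular, the lift visits every tile of the chain, which proves (i).

Now let $\eta$ be reduced, and let $0<\eps\le\eps_0/2$. We claim that, for large $n$, every $n$-chord has length less than $\eps$.

First suppose that for infinitely many $n$ there is an $n$-chord $s_n<t_n$ of length in $[\eps,2\eps]$. Passing to a subsequence, and using periodicity in the case of a loop, we may assume that $s_n\to s$ and $t_n\to t$. Then $\eta(s)=\eta(t)$. For $n\ge m$, the path $\eta[s_n,t_n]$ is homotopic in $\C\setminus P_m$ to a path inside a square of side $2^{-n}$. Since $\eta$ is at positive distance from $P_m$, it follows that $\eta[s,t]$ is contractible in $\C\setminus P_m$. This holds for all $m$, so $\eta[s,t]$ is null, which contradicts the choice of $\eps_0$.

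Fix a large $n$, so that no chord has length in $[\eps,2\eps]$, and suppose that a longer chord exists. By compactness, there is a shortest chord $s<t$ among those of length at least $\eps$. Its length exceeds $2\eps$. Let $S$ be a tile containing the lift at times $s$ and $t$. If the lift visited $S$ at some time in $(s,t)$, the chord would split into two shorter chords, one of length greater than $\eps$. So during $(s,t)$ the lift stays in a single component of the complement of $S$. Just after $s$ and just before $t$, it must then lie in the same neighbor of $S$. This gives a slightly shorter chord, again a contradiction. The claim is proved.

A null sub-path gives an $n$-chord for every $n$, so it has duration zero. For a loop, $0<1$ is not an $n$-chord when $n$ is large, so $\Pi_n(\eta)$ is defined. Finally, match each piece of $\eta$ between consecutive times $t_i$ with the corresponding vertex of $\Pi_n(\eta)$. By the claim and uniform continuity, the diameters of these pieces tend to zero uniformly. Hence $\Pi_n(\eta)\to\eta$. \qed

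\section{The Wiener sausage of a Brownian loop}

\begin{lemma}\label{lem:sausage}
Let $G=\{\beta\subset2\overline\D,\ \diam\beta\ge\frac14\}$. There is $C<\infty$ such that, for all $\eps\le\frac12$,
\[
\int_G\Area(\beta^{(\eps)})^2\,\mu^\BL(d\beta)\le C|\log\eps|^{-2}.
\]
\end{lemma}

\begin{proof}
Let $W=\Area(B[0,1]^{(\eps)})$. By Spitzer's estimate~\cite{Spi64}, $\mathbb E W\le C/|\log\eps|$. Write $\mathbb E W^4$ as an integral over four points, order the hitting times of their $\eps$-neighborhoods, and apply the strong Markov property. This gives $\mathbb E W^4\le4!\,(\mathbb EW)^4$.

Each half of a Brownian bridge of duration $t$ has density at most $2$ with respect to Brownian motion, after time reversal for the second half. Cutting into time intervals of length at most one, we find that the sausage area of the bridge has fourth moment at most $C(1+t)^4|\log\eps|^{-4}$.

The bridge has diameter in $[\frac14,4]$ with probability at most $Ce^{-c'(t+1/t)}$, for some $c'>0$. The measure $\mu^\BL$ is the mixture of the bridge laws with respect to $d^2z\,dt/(2\pi t^2)$, and on $G$ the root $z$ lies in $2\overline\D$. By the Cauchy--Schwarz inequality, the integral in the lemma is at most
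\[
C|\log\eps|^{-2}\int_0^\infty t^{-2}(1+t)^2e^{-c'(t+1/t)/2}\,dt,
\]
and the last integral is finite.
\end{proof}

\begin{thebibliography}{BGM62}
\footnotesize

\bibitem[BGM62]{BGM62} R.~M. Blumenthal, R.~K. Getoor and H.~P. McKean. Markov processes with identical hitting distributions. \emph{Illinois J. Math.}, 6:402--420, 1962.

\bibitem[BJ24]{BJ24} G. Baverez and A. Jego. The CFT of SLE loop measures and the Kontsevich--Suhov conjecture. arXiv:2407.09080, 2024.

\bibitem[Cai26]{Cai26} G. Cai. The Brownian loop-catcher. arXiv:2607.18070, 2026.

\bibitem[CC06]{CC06} J.~W. Cannon and G.~R. Conner. On the fundamental groups of one-dimensional spaces. \emph{Topology Appl.}, 153:2648--2672, 2006.

\bibitem[CG25]{CG25} G. Cai and Y. Gao. Uniqueness of generalized conformal restriction measures and Malliavin--Kontsevich--Suhov measures for $c\in(0,1]$. arXiv preprint, 2025.

\bibitem[Dav79]{Dav79} B. Davis. Brownian motion and analytic functions. \emph{Ann. Probab.}, 7:913--932, 1979.

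\bibitem[FHW88]{FHW88} Y. Fisher, J.~H. Hubbard and B.~S. Wittner. A proof of the uniformization theorem for arbitrary plane domains. \emph{Proc. Amer. Math. Soc.}, 104:413--418, 1988.

\bibitem[HL10]{HL10} B. Hambly and T. Lyons. Uniqueness for the signature of a path of bounded variation and the reduced path group. \emph{Ann. of Math. (2)}, 171:109--167, 2010.

\bibitem[KS07]{KS07} M. Kontsevich and Y. Suhov. On Malliavin measures, SLE, and CFT. \emph{Tr. Mat. Inst. Steklova}, 258:107--153, 2007.

\bibitem[Law11]{Law11} G.~F. Lawler. Defining SLE in multiply connected domains with the Brownian loop measure. arXiv:1108.4364, 2011.

\bibitem[L\'ev48]{Lev48} P. L\'evy. \emph{Processus stochastiques et mouvement brownien}. Gauthier-Villars, 1948.

\bibitem[LJ17]{LJ17} Y. Le Jan. Markov loops topology. arXiv:1707.05106, 2017.

\bibitem[LM84]{LM84} T.~J. Lyons and H.~P. McKean. Winding of the plane Brownian motion. \emph{Adv. Math.}, 51:212--225, 1984.

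\bibitem[LQ13]{LQ13} Y. Le Jan and Z. Qian. Stratonovich's signatures of Brownian motion determine Brownian sample paths. \emph{Probab. Theory Related Fields}, 157:209--223, 2013.

\bibitem[LSW01]{LSW01} G.~F. Lawler, O. Schramm and W. Werner. Values of Brownian intersection exponents II: plane exponents. \emph{Acta Math.}, 187:275--308, 2001.

\bibitem[LSW03]{LSW03} G.~F. Lawler, O. Schramm and W. Werner. Conformal restriction: the chordal case. \emph{J. Amer. Math. Soc.}, 16:917--955, 2003.

\bibitem[LW00]{LW00} G.~F. Lawler and W. Werner. Universality for conformally invariant intersection exponents. \emph{J. Eur. Math. Soc.}, 2:291--328, 2000.

\bibitem[LW04]{LW04} G.~F. Lawler and W. Werner. The Brownian loop soup. \emph{Probab. Theory Related Fields}, 128:565--588, 2004.

\bibitem[\O S82]{OS82} B. {\O}ksendal and D.~W. Stroock. A characterization of harmonic measure and Markov processes whose hitting distributions are preserved by rotations, translations and dilatations. \emph{Ann. Inst. Fourier}, 32(4):221--232, 1982.

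\bibitem[Spi64]{Spi64} F. Spitzer. Electrostatic capacity, heat flow, and Brownian motion. \emph{Z. Wahrsch. Verw. Gebiete}, 3:110--121, 1964.

\bibitem[Wer08]{Wer08} W. Werner. The conformally invariant measure on self-avoiding loops. \emph{J. Amer. Math. Soc.}, 21:137--169, 2008.

\bibitem[Wu15]{Wu15} H. Wu. Conformal restriction: the radial case. \emph{Stochastic Process. Appl.}, 125:552--570, 2015.

\bibitem[WX25]{WX25} Y. Wang and Y. Xue. The Brownian loop measure on Riemann surfaces and applications to length spectra. \emph{Comm. Pure Appl. Math.}, 78:2123--2148, 2025. Numbering as in arXiv:2406.09108.

\bibitem[Xie26]{Xie26} Z. Xie. Uniqueness of generalized conformal restriction measures. arXiv:2611.13809, 2026.

\end{thebibliography}

\end{document}
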